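\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\lf}{\mathrm{lf}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{The $\cZ$-boundaries of contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite-dimensional $\cZ$-boundaries of contractible open $n$-manifolds for $n\geq5$. They are the cohomology $(n-1)$-manifolds with the cohomology of a sphere for which one integer vanishes, or equivalently, of which some nonempty open subset embeds in $\R^n$. Local contractibility is not assumed. This yields necessary and sufficient conditions for a contractible open manifold to have a finite-dimensional $\cZ$-compactification.
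\end{abstract}
\maketitle

\section{Introduction}

A compactification $\overline M=M\sqcup Z$ of a manifold $M$ is a \emph{$\cZ$-compactification} if $\overline M$ is an ANR and there is a homotopy $H_t\colon\overline M\to\overline M$ with $H_0=\operatorname{id}$ and $H_t(\overline M)\subseteq M$ for $t>0$. The compactum $Z$ is then a \emph{$\cZ$-boundary} of $M$. Manifold boundaries are examples, as are the boundaries at infinity of closed aspherical manifolds with hyperbolic or CAT(0) fundamental group. Chapman and Siebenmann \cite{CS76} solved the existence problem after multiplication by the Hilbert cube $Q$.

\begin{theorem}[Chapman--Siebenmann]\label{Th: CS}
For an open manifold $M$, the product $M\times Q$ is $\cZ$-compactifiable if and only if
\begin{enumerate}
\item $M$ is inward tame,
\item the finiteness obstruction $\sigma_\infty(M)$ is zero, and
\item the torsion obstruction $\tau_\infty(M)$ is zero.
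\end{enumerate}
\end{theorem}

These conditions are necessary for $M$ itself to be $\cZ$-compactifiable. In dimensions $\geq5$ they are sufficient for $M\times[0,1]$ \cite{GG20}. Gu \cite{Gu21,Gu26} has shown that pseudo-collarability is not necessary. The central problem of the subject is raised in each of these papers and in \cite{GT03}.

\begin{question}\label{Q1}
Which open manifolds are $\cZ$-compactifiable?
\end{question}

The Hilbert cube theory also describes the boundaries. If $M$ is contractible and satisfies (1)--(3), then every compactum with the shape of the end of $M$ is a $\cZ$-boundary of $M\times Q$, by Chapman's complement theorem. In finite dimensions this is far from true, so Question \ref{Q1} comes with a companion.

\begin{question}\label{Q2}
Which compacta are $\cZ$-boundaries of contractible open $n$-manifolds?
\end{question}

A finite-dimensional such boundary must be a \emph{generalized $(n-1)$-sphere}, that is, a cohomology $(n-1)$-manifold with the cohomology of $S^{n-1}$; see \cite{Bes96,AG99}. Ancel and Guilbault \cite{AG99} proved that for $n\geq5$ it determines the manifold up to homeomorphism. On the existence side, homology spheres that are manifolds bound contractible manifolds \cite{Ker69}, and Quinn's resolution theorem \cite{Qui87} treats the generalized spheres that are ANRs. An ANR boundary, however, forces the fundamental group at infinity to be stable (see \cite{Gu26}). It is therefore of no help for the Davis manifolds, or for any of the other ends that motivate Question \ref{Q1}. To our knowledge, non-ANR boundaries have so far been obtained only together with special constructions of the manifold, as in \cite{AS85,Fis03,Gu26}.

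In \S\ref{Sub: obstruction} we attach to every generalized sphere $Z$ an integer $\theta(Z)$, defined up to sign. Our main result answers Question \ref{Q2} for finite-dimensional compacta.

\begin{theorem}[Boundary characterization theorem]\label{Th: main}
Let $n\geq5$ and let $Z$ be a finite-dimensional compactum. The following are equivalent.
\begin{enumerate}[(i)]
\item $Z$ is a $\cZ$-boundary of a contractible open $n$-manifold.
\item $Z$ is a generalized $(n-1)$-sphere, and some nonempty open subset of $Z$ embeds in $\R^n$.
\item $Z$ is a generalized $(n-1)$-sphere and $\theta(Z)=0$.
\end{enumerate}
\end{theorem}

We write $M_Z$ for the manifold in (i). Condition (ii) involves an arbitrarily small piece of $Z$, and the embedding may be as wild as one likes. Nevertheless it has global consequences.

\begin{corollary}\label{Cor: involution}
Let $Z$ be a generalized $(n-1)$-sphere, $n\geq5$, with a nonempty open subset that embeds in $\R^n$; for instance, let $Z$ have one manifold point. Then $Z$ is the fixed set of an involution of $S^n$ that interchanges two contractible complementary domains.
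\end{corollary}

For contractible manifolds we obtain the following answer to Question \ref{Q1}. The proper surgery obstruction $\lambda(f)$ is defined in \S\ref{Sub: proofs}.

\begin{theorem}\label{Th: characterization}
A contractible open $n$-manifold $M$, $n\geq5$, has a finite-dimensional $\cZ$-compactification if and only if
\begin{enumerate}[(a)]
\item $M$ satisfies Conditions (1)--(3) of Theorem \ref{Th: CS},
\item the end of $M$ has the shape of a generalized $(n-1)$-sphere $Z$ with $\theta(Z)=0$, and
\item for some such $Z$ there is an infinite simple homotopy equivalence $f\colon M\to M_Z$ with $\lambda(f)=0$.
\end{enumerate}
Conditions (a) and (b) alone hold if and only if $M$ has the infinite simple homotopy type of an open $n$-manifold with a finite-dimensional $\cZ$-compactification. In that case $M\times S^k$ is $\cZ$-compactifiable for all large $k$.
\end{theorem}

\begin{remark}
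Theorem \ref{Th: characterization} is a reduction, and it does not decide whether (a) implies (b) and (c). Condition (b) asks for a compactum in a given shape class, and we offer no test for it in terms of the fundamental group at infinity. We do not treat noncontractible manifolds, infinite-dimensional boundaries, or the case $n=4$.
\end{remark}

\begin{remark}
Our model is the proof of Quinn's theorem by Ferry and Pedersen \cite{FP95}, and $\theta$ plays the part of Quinn's obstruction. That proof does bounded surgery on $Z\times\R$, which requires $Z$ to be an ANR. We use instead the complement of $Z$ in a round ball. This space is locally contractible at infinity whatever $Z$ may be, and the cohomology manifold property alone gives it controlled Poincar\'e duality. The surgery theorem and the computation of the obstruction groups are quoted from \cite{FP95} and \cite{CP95}. That a boundary at infinity determines the resolution obstruction of a given homology manifold was observed by Bartels, L\"uck and Weinberger \cite{BLW10}. Here no such filling is available in advance.
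\end{remark}

The paper is organized as follows. Section \ref{Sec: conventions} fixes terminology. Section \ref{Sec: control} discusses generalized spheres, sets up control at infinity, and states the two quoted theorems. The main argument occupies Section \ref{Sec: main}. We establish duality in \S\ref{Sub: duality} and define $\theta$ in \S\ref{Sub: obstruction}. We construct $M_Z$ in \S\ref{Sub: filling}, show in \S\ref{Sub: local} that one local embedding forces $\theta$ to vanish, and assemble the proofs in \S\ref{Sub: proofs}.

\section{Conventions and notations}\label{Sec: conventions}

A \emph{compactum} is a compact metric space, and an \emph{open} manifold is noncompact and has no boundary. Contractible open manifolds of dimension $\geq5$ have essentially unique PL and smooth structures, so the choice of category is immaterial. We do surgery in the smooth category, and \emph{framed} means stably framed.

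Coefficients are integers unless indicated. Cohomology is \v Cech cohomology, $H^*_c$ has compact supports, and $H_*^{\lf}$ is locally finite (Borel--Moore) homology. Both $H_*$ and $H^*_c$ are covariant for inclusions of open sets. Hence, as $W$ ranges over the open neighborhoods of a point, they form inverse systems $\{H_*(W)\}$ and $\{H_c^*(W)\}$. A map from an inverse system $\{G_W\}$ to a group $G$ is a \emph{pro-isomorphism} if each $G_W\to G$ is onto, and each $W$ contains a $W'$ such that the kernel of $G_{W'}\to G$ maps to zero in $G_W$. For inward tameness, $\sigma_\infty$, $\tau_\infty$ and the shape of an end, see \cite{Gui16}.

We recognize $\cZ$-compactifications by the following criterion.

\begin{lemma}[{\cite[Prop. 2.1]{BM91}}]\label{Lem: BM}
Let $\overline M$ be a finite-dimensional compactum, and let $Z\subset\overline M$ be closed and nowhere dense, with $M=\overline M-Z$ an ANR. Suppose that every neighborhood $W$ of a point of $Z$ contains a neighborhood $W'$ of that point such that $W'\cap M\hookrightarrow W\cap M$ is null-homotopic. Then $\overline M$ is a $\cZ$-compactification of $M$.
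\end{lemma}

\section{Generalized spheres and control at infinity}\label{Sec: control}

\subsection{Generalized spheres}

\begin{definition}\label{Def: sphere}
A finite-dimensional compactum $Z$ is a \emph{generalized $(n-1)$-sphere} if $\widetilde H^*(Z)\cong\widetilde H^*(S^{n-1})$ and, for each $z\in Z$, the natural map
\[
\{H^*_c(U)\}_{z\in U\subsetneq Z}\longrightarrow\widetilde H^*(Z)
\]
is a pro-isomorphism.
\end{definition}

This is the classical notion of Wilder and Borel \cite{Wil49,Bor60}. The next fact is known \cite{Bes96,AG99}; we include a proof to match Definition \ref{Def: sphere}.

\begin{proposition}\label{Prop: necessity}
A finite-dimensional $\cZ$-boundary $Z$ of a contractible open $n$-manifold $M$ is a generalized $(n-1)$-sphere.
\end{proposition}

\begin{proof}
Since $\overline M$ is contractible,
\begin{equation}\label{eq: global}
\widetilde H^{q-1}(Z)\cong H^q_c(M)\cong H_{n-q}(M)\cong H_{n-q}(\overline M).
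\end{equation}
Let $W$ be an open neighborhood of $z\in Z$ in $\overline M$. Choose $\epsilon>0$ so that $z$ is not in the compact set
\[
H_\epsilon(\overline M)\cup\bigcup_{t\leq\epsilon}H_t(\overline M-W),
\]
and let $W'$ be the complement of this set. The inclusion of $(\overline M,\overline M-W)$ in $(\overline M,\overline M-W')$ is homotopic, as a map of pairs, to a map into $\overline M-W'$. So $H_c^*(W')\to H^*_c(W)$ is zero, and the system $\{H^*_c(W)\}$ is pro-trivial. This gives the first of the pro-isomorphisms
\[
\{H_c^{q-1}(W\cap Z)\}\cong\{H^q_c(W\cap M)\}\cong\{H_{n-q}(W\cap M)\}\cong\{H_{n-q}(W)\}.
\]
The second is Poincar\'e duality, and the third holds because $Z$ is a $\cZ$-set. All three are compatible with \eqref{eq: global}. Finally, $\{H_*(W)\}\to H_*(\overline M)$ is a pro-isomorphism because $\overline M$ is contractible and locally contractible.
\end{proof}

\subsection{The model and its metrics}

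From here through \S\ref{Sub: local}, $Z$ is a generalized $(n-1)$-sphere and $n\geq5$. Embed $Z$ in the boundary of a round Euclidean ball $D$ of large dimension, and put
\[
X=D-Z.
\]
Each point of $Z$ is an extreme point of $D$, so $X$ is convex. Triangulate $X$ so that the diameters of the simplices tend to zero as they leave compact sets. Unless stated otherwise, $W$ and $W'$ denote open subsets of $D$.

\begin{lemma}\label{Lem: cohomology}
The group $H^q_c(X)$ is infinite cyclic for $q=n$ and zero otherwise. For each $z\in Z$, the map $\{H^*_c(W\cap X)\}_{W\ni z}\to H^*_c(X)$ is a pro-isomorphism.
\end{lemma}

\begin{proof}
The coboundary $\delta\colon\widetilde H^{q-1}(Z)\to H_c^q(X)$ is an isomorphism. If $W$ is the intersection of $D$ with a small round ball about $z$, then $W$ is a half-space and $H^*_c(W)=0$. So $\delta\colon H^{q-1}_c(W\cap Z)\to H^q_c(W\cap X)$ is also an isomorphism. Now apply Definition \ref{Def: sphere}.
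\end{proof}

Fix a generator $[X]$ of $H_n^{\lf}(X)=\Hom(H_c^n(X),\Z)$.

Call $E\subseteq X\times X$ \emph{controlled} if, whenever $(x_i,y_i)\in E$ and one of the two sequences converges to a point of $Z$, the other converges to the same point. Finite unions, inverses and compositions of controlled sets are controlled. If $E$ is controlled, so is
\[
E^c=\{(x,\,tx+(1-t)y)\mid (x,y)\in E,\ 0\leq t\leq1\}.
\]
Indeed, suppose that $t_ix_i+(1-t_i)y_i\to z\in Z$, and pass to any subsequence along which $x_i$ and $y_i$ converge in $D$. One of the limits is the extreme point $z$, and hence both are. The other implication is clear.

\begin{definition}
A proper metric $d$ on $X$ that induces the given topology is \emph{admissible} if
\begin{enumerate}[(i)]
\item each set $\{(x,y)\mid d(x,y)\leq R\}$ is controlled,
\item the simplices of $X$ have uniformly bounded diameter, and
\item for each $R$ there is an $R'$ such that every $R$-ball contracts in the concentric $R'$-ball.
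\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem: metrics}
Given countably many controlled sets, there is an admissible metric that is bounded on each of them.
\end{lemma}

\begin{proof}
Let $\rho$ be the path metric in which all simplices are regular with unit edges. The set $\{\rho\leq1\}$ is controlled. Choose symmetric controlled sets $E_1\subseteq E_2\subseteq\cdots$ such that $E_1\supseteq\{\rho\leq1\}$, the set $E_k$ contains the $k$th given set, and $E_{k+1}\supseteq(E_k\circ E_k)\cup E_k^c$. Their union is $X\times X$. Let $\ell(x,y)$ be the least $k$ with $(x,y)\in E_k$, and put
\[
d(x,y)=\inf\sum_i\min\{\rho(x_i,x_{i+1}),\,\ell(x_i,x_{i+1})\},
\]
the infimum being taken over finite chains from $x$ to $y$.

This metric agrees with $\rho$ at distances less than $1$, and $E_k\subseteq\{d\leq k\}$. Conversely, a chain of total length at most an integer $R$ has at most $R$ steps measured by $\ell$. Each of them lies in $E_R$, and they are separated by runs of $\rho$-length at most $R$. Hence each $\{d\leq R\}$ lies in some $E_k$. This proves (i) and shows that $d$ is proper. Condition (ii) is clear. For (iii), contract along straight lines and use $E_k^c\subseteq E_{k+1}$.
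\end{proof}

\subsection{Controlled chain complexes}

Let $\cB$ be the following additive category. An object is a based free abelian group in which each basis element has a position in $X$, with finitely many in any compact set. A morphism is a homomorphism for which the pairs of positions of the nonzero matrix entries form a controlled set. Transposition is an involution on $\cB$. The \emph{support} of a chain is the set of positions of the basis elements occurring in it.

For an admissible metric $d$, let $\cC_d\subseteq\cB$ have the same objects and the $d$-bounded morphisms. By Lemma \ref{Lem: metrics}, $\cB$ is the directed union of the $\cC_d$. Therefore
\begin{equation}\label{eq: colimit}
L^h_n(\cB)=\varinjlim_d L_n^h(\cC_d).
\end{equation}
For a nonempty closed set $A\subseteq Z$, let $\cB_A$ be the full subcategory of objects whose positions accumulate only on $A$. In the quotient $\cB/\cB_A$, morphisms that factor through $\cB_A$ are set equal to zero.

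Let $C$ be a chain complex of finite length in $\cB$, and let $C^W$ consist of the chains $c$ such that $c$ and $\partial c$ are supported in $W$. The \emph{local homology} of $C$ at $z\in Z$ is the system $\{H_*(C^W)\}_{W\ni z}$. Since $\partial$ is controlled, $\{C^W\}$ is pro-isomorphic in each degree to the system of all chains supported in $W$. So a controlled chain map and its mapping cone give a long exact sequence in local homology.

Two examples will be used. If $f\colon V\to X$ is a proper map and $V$ is triangulated finely enough, then $C_*(V)$ is a complex in $\cB$, with local homology $\{H_*(f^{-1}(W\cap X))\}$. The transpose of $C_*(X)$ is the complex $C_c^*(X)$ of finite cochains, with local homology $\{H^*_c(W\cap X)\}$.

\begin{lemma}\label{Lem: contraction}
Let $C$ be a chain complex of finite length in $\cB$.
\begin{enumerate}[(i)]
\item If $C$ is acyclic and its local homology is pro-trivial at every point of $Z$, then $C$ is contractible in $\cB$.
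\item If the local homology of $C$ is pro-trivial at every point of an open set $U\subsetneq Z$, then $C$ is contractible in $\cB/\cB_{Z-U}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), put $U=Z$. All distances in this proof are Euclidean. We define a contraction $\Gamma$ by induction on the degree. Let $e$ be a basis element at $x$, and put $c=e-\Gamma\partial e$. Let $r(e)\in[0,\infty]$ be the infimum of the radii of balls about $x$ that support a chain with boundary $c$.

In case (i), $c$ is a cycle, so $r(e)$ is finite. Choose $\Gamma e$ with boundary $c$ and with support within $r(e)+\dist(x,Z)$ of $x$. In case (ii), do the same if $r(e)<\dist(x,Z-U)$, and put $\Gamma e=0$ otherwise.

Suppose that basis elements $e_i$ have positions $x_i\to z\in U$. By induction the chains $c_i$ are eventually cycles, and their supports converge to $z$. Local acyclicity gives $r(e_i)\to0$. So eventually $\partial\Gamma e_i=c_i$, and the supports of the $\Gamma e_i$ converge to $z$. If instead $x_i\to z\in Z-U$, then $\Gamma e_i$ is supported within $2\dist(x_i,Z-U)$ of $x_i$, so again the supports converge to $z$. A compact set contains only finitely many basis elements, so $\Gamma$ is controlled.

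In case (i), $\partial\Gamma+\Gamma\partial=1$. In case (ii), this identity fails only on a set of basis elements accumulating in $Z-U$, so it holds in $\cB/\cB_{Z-U}$.
\end{proof}

\subsection{Two quoted theorems}

Below, $K_q$ denotes nonconnective $K$-theory, and $L_q^{-\infty}$ denotes quadratic $L$-theory with decoration $-\infty$.

\begin{theorem}[Carlsson--Pedersen \cite{CP95}]\label{Th: CP}
There are Steenrod homology theories $h^K$ and $h^L$ on compacta, with coefficient groups $K_*(\Z)$ and $L_*(\Z)$, and isomorphisms
\[
K_q(\cB_A)\cong\widetilde h^K_{q-1}(A),\qquad L_q^{-\infty}(\cB_A)\cong\widetilde h^L_{q-1}(A),
\]
natural in the nonempty closed set $A\subseteq Z$. Moreover, the sequence
\[
L_q^{-\infty}(\cB_A)\longrightarrow L_q^{-\infty}(\cB)\longrightarrow L_q^{-\infty}(\cB/\cB_A)
\]
is exact.
\end{theorem}

By a \emph{normal map} we mean a proper map $f\colon V\to X$, where $V$ is a framed $n$-manifold without boundary and $f_*[V]=[X]$. The bounded surgery theorem of \cite{FP95} applies to bounded Poincar\'e complexes that are boundedly $(-1)$-, $0$- and $1$-connected over their control space. For the identity map $X\to(X,d)$, these connectivity hypotheses follow from admissibility. The theorem then reads as follows; see also \cite{Ran92} for the algebra.

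\begin{theorem}[Ferry--Pedersen \cite{FP95}]\label{Th: FP}
Let $n\geq5$, and let $d$ be an admissible metric for which
\[
[X]\cap-\colon C_c^{n-*}(X)\longrightarrow C_*(X)
\]
is a chain equivalence in $\cC_d$. A normal map $f\colon V\to X$ has an obstruction $\sigma_d(f)\in L^h_n(\cC_d)$, which is invariant under proper framed bordism. It is the cobordism class of the quadratic kernel of $f$, whose underlying complex is equivalent, up to a shift, to the mapping cone of $C_*(V)\to C_*(X)$. It vanishes if and only if $f$ is bordant to a normal map that is a $d$-bounded homotopy equivalence.
\end{theorem}

\section{$\cZ$-boundaries of contractible manifolds}\label{Sec: main}

\subsection{Poincar\'e duality at infinity}\label{Sub: duality}

\begin{proposition}\label{Prop: duality}
The map $[X]\cap-\colon C_c^{n-*}(X)\to C_*(X)$ is a chain equivalence in $\cB$, and hence in $\cC_d$ for all sufficiently large admissible $d$.
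\end{proposition}

\begin{proof}
The simplicial cap product moves supports only within simplices, so it is a morphism in $\cB$. For $z\in Z$, consider the commutative square
\[
\begin{array}{ccc}
\{H_c^{n-*}(W\cap X)\}_{W\ni z}&\longrightarrow&\{H_*(W\cap X)\}_{W\ni z}\\
\downarrow&&\downarrow\\
H_c^{n-*}(X)&\longrightarrow&H_*(X).
\end{array}
\]
Both groups in the bottom row are $\Z$, concentrated in degree $0$. The bottom map is evaluation on $[X]$, so it is an isomorphism. The left map is a pro-isomorphism by Lemma \ref{Lem: cohomology}. So is the right map, because $W\cap X$ is convex whenever $W$ is. Hence the top map is a pro-isomorphism.

Thus the mapping cone of $[X]\cap-$ is acyclic and has pro-trivial local homology at every point. By Lemma \ref{Lem: contraction}(i) it is contractible in $\cB$. A contraction consists of finitely many morphisms, so Lemma \ref{Lem: metrics} gives the last assertion.
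\end{proof}

\subsection{The obstruction}\label{Sub: obstruction}

For an open set $Y\subseteq X$, let $\Omega_n(Y)$ be the proper bordism group of framed $n$-manifolds mapping properly to $Y$. Taking preimages defines restriction to smaller open sets.

\begin{lemma}\label{Lem: germs}
\begin{enumerate}[(i)]
\item $L_n^h(\cB)\cong L_n^{-\infty}(\cB)\cong\Z$. For every nonempty open $U\subsetneq Z$, this group injects into $L_n^{-\infty}(\cB/\cB_{Z-U})$.
\item Passing to fundamental classes gives isomorphisms $\Omega_n(X)\cong H_n^{\lf}(X)=\Z$ and, for each $z\in Z$,
\[
\varinjlim_{W\ni z}\Omega_n(W\cap X)\cong\varinjlim_{W\ni z}\Hom(H^n_c(W\cap X),\Z).
\]
Restriction maps $\Omega_n(X)$ isomorphically onto this direct limit.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be a Steenrod homology theory and let $Y$ be a finite-dimensional, locally compact, separable metric space. Write $h^{\lf}_*(Y)$ for the reduced homology of the one-point compactification. There is a spectral sequence
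\[
E^2_{pq}=H_p^{\lf}(Y;h_q(\mathrm{pt}))\Longrightarrow h^{\lf}_{p+q}(Y)
\]
with at most $\dim Y+1$ nonzero columns \cite{KS77}. Its $E^2$ term is computed by
\[
0\to\Ext(H_c^{p+1}(Y),G)\to H^{\lf}_p(Y;G)\to\Hom(H^p_c(Y),G)\to0.
\]
Both are natural under restriction to open subsets, and direct limits are exact. So a pro-isomorphism $\{H^*_c(Y_i)\}\to H^*_c(Y)$, for open sets $Y_i\subseteq Y$, induces an isomorphism $h_*^{\lf}(Y)\to\varinjlim h_*^{\lf}(Y_i)$.

For (ii), apply this to stable homotopy theory, for which $h_n^{\lf}=\Omega_n$ by the Pontryagin--Thom construction. By Lemma \ref{Lem: cohomology} only the column $p=n$ is nonzero, both for $X$ and in the direct limit.

For (i), take $Y=Z-\{z_0\}$ with $z_0\notin U$, and let the $Y_i$ be the neighborhoods in $U$ of a point of $U$. By Definition \ref{Def: sphere}, we get $\widetilde h_q(Z)\cong h_{q-n+1}(\mathrm{pt})$. We also get that $\widetilde h_q(Z)\to h_q(Z,Z-U)$ is injective, since it factors an isomorphism. Hence $\widetilde h_q(Z-U)\to\widetilde h_q(Z)$ is zero.

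Theorem \ref{Th: CP} now gives $L_n^{-\infty}(\cB)\cong L_0(\Z)=\Z$, together with the asserted injectivity. It also gives $K_q(\cB)\cong K_{q-n}(\Z)=0$ for $q\leq0$. The Rothenberg sequences \cite{Ran92} then identify $L_n^h(\cB)$ with $L_n^{-\infty}(\cB)$.
\end{proof}

By Lemma \ref{Lem: germs}(ii), a normal map $f\colon V\to X$ exists and is unique up to proper framed bordism. By Proposition \ref{Prop: duality}, Theorem \ref{Th: FP} applies to it for all large $d$.

\begin{definition}
The integer $\theta(Z)$ is the image of $\sigma_d(f)$ in $L_n^h(\cB)\cong\Z$.
\end{definition}

Up to sign, $\theta(Z)$ does not depend on the embedding $Z\subset\partial D$. Given a second embedding $Z\subset\partial D'$, extend the identity of $Z$ to maps $D\to D'$ and $D'\to D$ that send all other points into the interiors. Straight-line homotopies show that these maps restrict to inverse controlled homotopy equivalences between $D-Z$ and $D'-Z$. They identify the two categories, the normal maps and their kernels.

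\subsection{Construction of the contractible manifold}\label{Sub: filling}

\begin{proposition}\label{Prop: filling}
If $\theta(Z)=0$, then $Z$ is a $\cZ$-boundary of a contractible open $n$-manifold.
\end{proposition}

\begin{proof}
By \eqref{eq: colimit}, $\sigma_d(f)=0$ for some admissible $d$. Theorem \ref{Th: FP} provides an $n$-manifold $M$ without boundary and a proper map $f\colon M\to X$ that is a $d$-bounded homotopy equivalence. Let $g\colon X\to M$ be a bounded homotopy inverse. The manifold $M$ is contractible because $X$ is convex.

We transfer the boundary $Z$ from $X$ to $M$, as in \cite[Lemma 1.4]{Bes96}. With $M^+=M\cup\{\infty\}$ the one-point compactification, put
\[
\overline M=\{(m,f(m))\mid m\in M\}\cup(\{\infty\}\times Z)\subset M^+\times D.
\]
This set is compact because $f$ is proper, and we identify it with $M\sqcup Z$. It is a countable union of compacta of dimension at most $\max\{n,\dim Z\}$, so it is finite-dimensional. The preimages of the neighborhoods of $z\in Z$ under the projection $\overline M\to D$ form a neighborhood basis at $z$.

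Sets that are $d$-bounded are controlled. So $fg(x)\to z$ as $x\to z$, and $Z$ is nowhere dense in $\overline M$. For the same reason, any neighborhood $W$ of $z$ contains a convex neighborhood $W'$ with two properties:
\begin{itemize}
\item $g(W'\cap X)\subseteq f^{-1}(W\cap X)$;
\item the homotopy from $\operatorname{id}_M$ to $gf$ keeps $f^{-1}(W'\cap X)$ inside $f^{-1}(W\cap X)$.
\end{itemize}
The inclusion $f^{-1}(W'\cap X)\hookrightarrow f^{-1}(W\cap X)$ therefore factors, up to homotopy, through the convex set $W'\cap X$. Lemma \ref{Lem: BM} completes the proof.
\end{proof}

\subsection{Locally embedded generalized spheres}\label{Sub: local}

\begin{proposition}\label{Prop: local}
If a nonempty open subset $U$ of $Z$ embeds in $\R^n$, then $\theta(Z)=0$.
\end{proposition}

\begin{proof}
We find one side of $U$ in $\R^n$, splice it into a normal map, and apply Lemma \ref{Lem: germs}(i). We may assume $U\neq Z$. Identify $U$ with its image in $\R^n$ and fix $z\in U$. Since $U$ is locally compact, there is an open ball $B\subset\R^n$ about $z$ with $\overline B\cap U$ compact.

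\smallskip
\emph{Step 1: one side of $U$ is locally acyclic.}
For every open ball $O\subseteq B$, the coboundary and Poincar\'e duality give natural isomorphisms
\begin{equation}\label{eq: Alexander}
H_c^{q-1}(O\cap U)\cong\widetilde H_{n-q}(O-U).
\end{equation}
Let $\omega\colon H_c^{n-1}(B\cap U)\to H^{n-1}(Z)\cong\Z$ be the natural map. Under \eqref{eq: Alexander}, $\omega$ becomes a homomorphism on $\widetilde H_0(B-U)$. So there is a locally constant function $\chi\colon B-U\to\Z$, unique up to an additive constant, such that $\omega([a]-[b])=\chi(a)-\chi(b)$.

Let $y\in B\cap U$, and let $O$ range over the balls about $y$. By Definition \ref{Def: sphere} and \eqref{eq: Alexander}, the system $\{\widetilde H_p(O-U)\}$ is pro-trivial for $p\neq0$. For $p=0$, it is mapped pro-isomorphically to $\Z$ by $\omega$. Hence each $O$ contains an $O'$ such that the image of $\widetilde H_0(O'-U)$ in $\widetilde H_0(O-U)$ is mapped isomorphically onto $\Z$ by $\omega$. This means that exactly two components of $O-U$ meet $O'$, and that the values of $\chi$ on them differ by $1$.

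Apply this at $y=z$, shrink $B$, and add a constant, so that $\chi$ takes only the values $0$ and $1$. Put $V=\chi^{-1}(1)$. This is an open subset of $\R^n$, and hence a framed manifold. At each $y\in B\cap U$, exactly one of the two components just described lies in $V$. Therefore
\begin{equation}\label{eq: side}
\{\widetilde H_*(O\cap V)\}_{O\ni y}\text{ is pro-trivial for every }y\in B\cap U.
\end{equation}

\smallskip
\emph{Step 2: this side is a normal map near $z$.}
Put $F=\overline B\cap U$. Extend the inclusion $F\to Z$ to a map $\phi_0\colon\overline B\to D$. Taking the center of $D$ as origin, set
\[
\phi(x)=\bigl(1-\min\{1,\dist(x,F)\}\bigr)\,\phi_0(x).
\]
Then $\phi^{-1}(Z)=F$. Choose a neighborhood $W$ of $z$ in $D$ that misses the compact set $\phi(\partial B)\cup(Z-(B\cap U))$. The map $\phi^{-1}(W)\to W$ is proper, and $V_W=V\cap\phi^{-1}(W)$ is open and closed in $\phi^{-1}(W\cap X)$. So $\phi\colon V_W\to W\cap X$ is proper.

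For $y\in W\cap Z$ we have $\phi^{-1}(y)=\{y\}$. So the preimages of the neighborhoods of $y$ in $D$ form a neighborhood basis at $y$ in $\R^n$. By \eqref{eq: side} and the convexity of $X$, the map $\phi$ induces a pro-isomorphism of local homology at $y$.

Evaluating a class in $H^n_c(B-U)\cong H_0(B-U)$ on $[V]$ is the same as evaluating $\chi$ on it. For $u\in H_c^{n-1}(W\cap Z)$, naturality of the coboundary therefore gives
\[
\langle\phi^*\delta u,[V_W]\rangle=\pm\,\omega(u)=\pm\,\langle\delta u,[X]\rangle,
\]
with signs independent of $u$. For a cofinal family of $W$, the map $\delta$ is onto $H^n_c(W\cap X)$. So, after orienting $V$ suitably, $\phi_*[V_W]$ and $[X]$ have the same germ at $z$.

\smallskip
\emph{Step 3: splicing.}
Let $f_0\colon V_0\to X$ be any normal map. By Lemma \ref{Lem: germs}(ii), after shrinking $W$ there is a proper framed bordism $\Phi\colon T\to W\cap X$ from $f_0^{-1}(W\cap X)$ to $V_W$. We may assume that $\Phi$ is constant along the lines of collars on the two ends of $T$.

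Choose smooth functions $t,\beta\colon T\to[0,1]$ as follows. The function $t$ equals $0$ exactly on the first end and $1$ exactly on the second, and it is a collar coordinate near each end. The function $\beta$ is constant along collar lines, equals $1$ over a neighborhood $W'$ of $z$, and equals $0$ over the complement of a compact subset of $W$.

Near the ends of $T$, the set $\{t=\beta\}$ is a graph. After a small perturbation of $t$ away from the ends, it is a framed $n$-manifold. It coincides with $V_0$ where $\beta=0$ and with $V_W$ where $\beta=1$. Adding the part of $V_0$ over $X-W$, we obtain a proper map $f_1\colon V_1\to X$ from a framed manifold, which agrees with $\phi$ over $W'\cap X$. By Step 2 and Lemma \ref{Lem: germs}(ii), $f_1$ is a normal map.

By Step 2, the mapping cone of $C_*(V_1)\to C_*(X)$ has pro-trivial local homology at every point of $U'=W'\cap Z$. By Lemma \ref{Lem: contraction}(ii), the kernel of $f_1$ is contractible in $\cB/\cB_{Z-U'}$. So $\theta(Z)$ maps to zero in $L_n^{-\infty}(\cB/\cB_{Z-U'})$, and Lemma \ref{Lem: germs}(i) gives $\theta(Z)=0$.
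\end{proof}

\subsection{Proofs of the theorems}\label{Sub: proofs}

We use the doubling theorem of Ancel and Guilbault \cite{AG99}: if $\overline M=M\sqcup Z$ is a finite-dimensional $\cZ$-compactification of an open $n$-manifold and $n\geq5$, then $\overline M\cup_Z\overline M$ is a closed topological $n$-manifold.

\begin{proof}[Proof of Theorem \ref{Th: main}]
Assume (i). Then $Z$ is a generalized sphere by Proposition \ref{Prop: necessity}. It lies in the $n$-manifold $\overline M\cup_Z\overline M$, so its small open subsets embed in $\R^n$. This is (ii). The implications (ii)$\Rightarrow$(iii) and (iii)$\Rightarrow$(i) are Propositions \ref{Prop: local} and \ref{Prop: filling}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: involution}]
By Theorem \ref{Th: main} we may form the closed manifold $P=\overline M_Z\cup_Z\overline M_Z$. A covering of $P$ is trivial over each contractible half, and $Z$ is connected. So the covering is trivial, and $P$ is simply connected. The Mayer--Vietoris sequence shows that $P$ has the cohomology of $S^n$. Thus $P$ is homeomorphic to $S^n$, and the required involution interchanges the two halves.
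\end{proof}

For Theorem \ref{Th: characterization} we use the following standard facts.
\begin{itemize}
\item The product of a compact absolute retract with $Q$ is homeomorphic to $Q$. Two $\cZ$-sets in $Q$ have the same shape if and only if their complements are homeomorphic \cite{Cha76}.
\item Locally finite polyhedra have the same infinite simple homotopy type if and only if their products with $Q$ are homeomorphic; see \cite{CS76}.
\item Finite-dimensional polyhedra of the same infinite simple homotopy type have homeomorphic closed regular neighborhoods in Euclidean spaces of large dimension \cite{Sie70}.
\item A $\cZ$-boundary has the shape of the end \cite{Gui16}.
\end{itemize}

Let $f\colon M\to M_Z$ be an infinite simple homotopy equivalence. Since $M_Z$ is contractible and $G/PL$ is simply connected, there is a proper normal bordism from $f$ to the identity, and it is unique up to bordism relative to its ends. We define $\lambda(f)$ to be its obstruction in the proper surgery group $L^s_{n+1}(M_Z)$ of Taylor \cite{Tay71}. This class vanishes exactly when the bordism can be surgered, relative to its ends, to a proper $s$-cobordism.

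\begin{proof}[Proof of Theorem \ref{Th: characterization}]
Assume (a) and (b). By Theorem \ref{Th: CS}, $M\times Q$ has a $\cZ$-compactification, which is an absolute retract. Multiplying it by $Q$ gives $M\times Q\approx Q-A$, where $A$ is a $\cZ$-set with the shape of the end of $M$. By Theorem \ref{Th: main} the manifold $M_Z$ exists. Likewise $M_Z\times Q\approx Q-A'$, where $A'\approx Z\times Q$ is a $\cZ$-set. By (b), $A$ and $A'$ have the same shape, so $M\times Q\approx M_Z\times Q$. Hence $M$ and $M_Z$ have the same infinite simple homotopy type.

Both manifolds are contractible, so their normal bundles in high-dimensional Euclidean spaces are trivial. Thus $M\times D^{k+1}\approx M_Z\times D^{k+1}$ for large $k$. Passing to boundaries gives $M\times S^k\approx M_Z\times S^k$, which has the $\cZ$-compactification $\overline M_Z\times S^k$. If (c) also holds, then $M$ is homeomorphic to $M_Z$ by the proper $s$-cobordism theorem \cite{Sie70}.

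Conversely, suppose that $M$ has the infinite simple homotopy type of an open $n$-manifold $M'$ with a finite-dimensional $\cZ$-boundary $Z$. Then $M\times Q\approx M'\times Q$ is $\cZ$-compactifiable, which gives (a). The manifold $M'$ is contractible, so $Z$ is a generalized sphere with $\theta(Z)=0$ by Theorem \ref{Th: main}. Since $Z$ has the shape of the end of $M$, we get (b). If $M'=M$, then $M=M_Z$ and the identity map satisfies (c).
\end{proof}

\end{document}
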